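\documentclass[12pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{The probability that a unimodular lattice has no short vectors,
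and an improvement of the Conway--Thompson bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a positive definite unimodular lattice of large rank $n$, odd or
even, chosen at random according to mass. We estimate the probability that $L$
has no non-zero vector of norm at most $R$. If $\lambda$, an explicit
approximation to the mean number of pairs $\pm x$ of such vectors, is at most
$n/2000$, then this probability is within $e^{-n/200}$ of $e^{-\lambda}$.
Hence the Conway--Thompson bound for the packing density of unimodular lattices
can be improved by a factor of order $n$ in every large rank. For infinitely
many ranks we obtain a factor of order $n\log\log n$.

\medskip\noindent
\emph{Keywords:} unimodular lattice, minimum, mass formula, inclusion-exclusion
\end{abstract}

\section{Introduction}\label{S:intro}

Let $L$ be a positive definite integral lattice of rank $n$, and let $\min(L)$
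be the least norm $x\cdot x$ of a non-zero vector $x\in L$. If $L$ is
\emph{unimodular}, that is, of determinant~$1$, then its sphere packing has
density $2^{-n}\omega_n\min(L)^{n/2}$, where $\omega_n$ is the volume of the
unit ball in $\R^n$. Conway and Thompson proved that some odd unimodular
lattice of rank $n$ has minimum at least the integer nearest to
$(5/(3\omega_n))^{2/n}$, see \cite[Chapter~II, Theorem~9.5]{MH}. A similar
bound holds for even lattices when $8\mid n$, see \cite[Chapter~7]{CS}. In both
cases one obtains
\begin{equation}\label{E:CT}
  \min(L)\ge\frac{n+\log n}{2\pi e}-O(1),
\end{equation}
and a density of order $2^{-n}$. Our goal is to improve \eqref{E:CT} by an
unbounded amount. The best minimum continues to be studied in individual ranks,
see for example \cite{Harada}, but we know of no such improvement for large $n$
since \eqref{E:CT} was published in 1973.

Much more is known if integrality is dropped. The counterpart of \eqref{E:CT}
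is then the Minkowski--Hlawka bound. Rogers \cite{Rogers47} improved that
density by a factor of order $n$, Venkatesh \cite{Venkatesh} by a factor of
order $n\log\log n$ for infinitely many $n$, and Klartag \cite{Klartag} by a
factor of order $n^2$; see \cite{GGS} for later work. These proofs do not yield
integral lattices of determinant~$1$. They either deform a lattice by a real
linear map, or average over a space in which the integral lattices have measure
zero.

We show that the gains of Rogers and of Venkatesh can both be achieved by
unimodular lattices. Proportions of lattices are always taken \emph{by mass},
so the isometry class of $L$ has weight proportional to $1/|\mathrm{Aut}(L)|$.

\begin{theorem}\label{T:main}
  There is an absolute constant $n_0$ for which the following holds. Let
  $n\ge n_0$, and let the type and the number $X$ be as in a line of
  Table~$\ref{tab1}$. Let $k$ be a positive integer, even if the type is even,
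  such that $\omega_nk^{n/2}\le X$. Then some unimodular lattice of rank $n$
  and of the given type has minimum at least $k$. In the first two lines, the
  proportion of such lattices is at least $\frac12\exp(-\omega_nk^{n/2}/2)$.
\end{theorem}

\begin{table}[!ht]
  \caption{The number $X$ in Theorem~\ref{T:main}; $\varphi$ is Euler's function.}
  \label{tab1}
  \centering
  \begin{tabular}{llll}
    \toprule
    Case & Type & $X$ & Conditions\\
    \midrule
    quadratic & odd  & $n/1000$ & none\\
    quadratic & even & $n/1000$ & $8\mid n$\\
    hermitian & even & $m-1$    & $n=200\,\varphi(m)$ and $15\mid m$\\
    \bottomrule
  \end{tabular}
\end{table}

Consequently there is an absolute constant $c>0$ such that, for all large $n$,
some odd unimodular lattice $L$ of rank $n$, and also some even one if
$8\mid n$, has
\begin{equation}\label{E:all}
  \min(L)\ge\frac{n+3\log n}{2\pi e}-O(1)
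  \quad\text{and density at least}\quad cn2^{-n}.
\end{equation}
For infinitely many $n$, some even unimodular lattice $L$ of rank $n$ has
\begin{equation}\label{E:some}
  \text{density at least}\quad c\,n(\log\log n)\,2^{-n}.
\end{equation}
The first two lines of Table~\ref{tab1} come from an asymptotic formula for the
probability that $L$ has no short vectors (Theorem~\ref{T:Q}). It holds,
uniformly in the determinant, in every genus whose discriminant group can be
generated by $n/2$ elements.

Our approach follows that of Glasby, Niemeyer and Praeger \cite{GNP}, who bound
the probability that a random non-degenerate subspace of a finite classical
space meets a fixed one. They split the points to be avoided into orbits, and
evaluate the contribution of each orbit by double counting. When this first
estimate is too weak, they use truncated inclusion-exclusion and sort the
tuples of points by the isometry type of their span \cite[Section~5.1]{GNP}.
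For lattices the double count is Siegel's formula \cite{Siegel}, and the first
estimate is the argument of Conway and Thompson. We carry out the second step,
with $\lfloor n/200\rfloor$ terms in place of three.

Several earlier results are close to ours in method. Rogers \cite{Rogers56} and
Schmidt \cite{Schmidt} obtained Poisson estimates for random real lattices, and
the idea of sieving with linearly independent tuples is Schmidt's. King
\cite{King} used Siegel's formula for sublattices of higher rank to compute the
mass of the even unimodular lattices of rank $32$ without roots. For codes,
higher moments improve the Gilbert--Varshamov bound by a factor of order
$\sqrt n$ \cite{HHLT}, and Yuan and Zhu \cite{YZ} recently reached a factor of
order $n$ for linear and symplectic self-orthogonal codes. The additional
difficulty here is a sum over integral Gram matrices, with order $n^2$ entries,
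which must be evaluated with exponentially small error. In the hermitian case
we use Venkatesh's idea that roots of unity permute the short vectors freely.
Unimodular lattices with such automorphisms were studied by Bayer-Fluckiger
\cite{Bayer}.

We do not change the leading term $n/(2\pi e)$ of \eqref{E:CT}, and we do not
reach Klartag's bound, see Remark~\ref{R:limit}.

\begin{problem}\label{P:open}
  Are there unimodular lattices of density at least $cn^22^{-n}$, for some
  constant $c>0$ and infinitely many ranks $n$?
\end{problem}

We deduce Theorem~\ref{T:main} from Theorems~\ref{T:Q} and~\ref{T:H}.

\section{Notation and plan for proving Theorem~\ref{T:main}}\label{S:plan}

Throughout, $n$ exceeds a suitable absolute constant, and all implied constants
are absolute. We write $\ee(x)=e^{2\pi ix}$ and $|x|=\sqrt{x\cdot x}$, and put
\[
  \ell=\lfloor n/200\rfloor\qquad\text{and}\qquad\eta=e^{-n/50}.
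\]
Let $\cG$ be a genus of positive definite integral lattices of rank $n$ and
determinant $\Delta$. Let $\eps=2$ if its lattices are even, and $\eps=1$
otherwise. Writing $L^*$ for the dual of $L\in\cG$, we assume that
\begin{equation}\label{E:hyp}
  L^*/L\ \text{can be generated by at most $n/2$ elements.}
\end{equation}
The odd unimodular lattices of rank $n$ form such a genus, and so do the even
ones when $8\mid n$, see \cite[Chapter~15]{CS}. The symbols $\Pr$ and $\E$
refer to a lattice $L\in\cG$ chosen according to mass. Define
\begin{equation}\label{E:lambda}
  V(t)=\frac{\omega_nt^{n/2}}{\sqrt\Delta},\qquad
  \alpha(t)=V'(t)=\frac{nV(t)}{2t},\qquad
  \lambda(R)=\frac\eps2\sum_{t\in\eps\Z,\ 0<t\le R}\alpha(t).
\end{equation}

\begin{lemma}\label{L:basic}
  \begin{enumerate}[{\rm (a)}]
  \item If $R\in\eps\Z$ and $R\ge0$, then $V(R)\le2\lambda(R)\le V(R+\eps)$.
  \item If $1\le X\le n^2$ and $\omega_nt^{n/2}=X$, then
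    $t=(n+\log n+2\log X)/(2\pi e)+O(1)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  As $\alpha$ is increasing,
  $V(t)-V(t-\eps)\le\eps\alpha(t)\le V(t+\eps)-V(t)$ for $t\ge\eps$, and (a)
  follows by summation. Stirling's formula gives
  $\omega_n\sim(2\pi e/n)^{n/2}(\pi n)^{-1/2}$. Thus in (b) we have
  $2\pi et=n\exp\big((\log n+2\log X+O(1))/n\big)$, as required.
\end{proof}

Fix a positive $R\in\eps\Z$, and put $\lambda=\lambda(R)$ and $\rho=4R/5$. A
vector is \emph{short} if it is non-zero and has norm at most $R$. Let $\cP(L)$
be the set of pairs $\pm x$ of short vectors of $L$. We want the probability
that $\cP(L)$ is empty. The mean of $|\cP(L)|$ turns out to be close to
$\lambda$, so the union bound gives no information once $\lambda$ is large. We
use instead the following form of inclusion-exclusion, in which only a chosen
family of subsets is counted.

\begin{lemma}\label{L:IE}
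  Let $\cF$ be a non-empty family of subsets of a finite set $\cP$, closed
  under taking subsets. Let $S_j$ be the number of members of $\cF$ of size
  $j$, and let $B_j$ be the number of these members $Y$ for which
  $Y\cup\{y\}\notin\cF$ for some $y\in\cP$. Put $\chi=1$ if $\cP$ is empty, and
  $\chi=0$ otherwise. Then
  \[
    \Big|\chi-\sum_{j=0}^{\ell}(-1)^jS_j\Big|\le S_\ell+\sum_{j=0}^{\ell-1}B_j.
  \]
\end{lemma}

\begin{proof}
  The left side is zero if $\cP$ is empty. Otherwise fix $y\in\cP$, and match
  each $Y\in\cF$ with $y\in Y$ and $|Y|\le\ell$ to $Y\setminus\{y\}$. Matched
  sets cancel in the alternating sum. An unmatched $Y\in\cF$ with $|Y|<\ell$
  satisfies $Y\cup\{y\}\notin\cF$.
\end{proof}

Call a tuple $(x_1,\dots,x_j)$ of vectors in a Euclidean space \emph{good} if
\begin{enumerate}[{\rm (i)}]
\item the $x_i$ are linearly independent, with $\rho<x_i\cdot x_i\le R$, and
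\item the only short vectors of $M=\Z x_1+\dots+\Z x_j$ are
  $\pm x_1,\dots,\pm x_j$.
\end{enumerate}
Every non-zero vector of $M$ then has norm greater than $\rho$. Goodness
depends only on the Gram matrix, is unaffected by permutations and sign
changes, and passes to subtuples. The empty tuple is good. We shall apply
Lemma~\ref{L:IE} with $\cP=\cP(L)$ and with $\cF$ the family of sets
$\{\pm x_1,\dots,\pm x_j\}$ arising from good tuples in $L$. From now on $S_j$
and $B_j$ refer to this family. The next lemma explains the choice of $\rho$.

\begin{lemma}\label{L:extend}
  Let $(x_1,\dots,x_j)$ be good, let $v$ be short, and let $h$ be the squared
  distance from $v$ to $\R x_1+\dots+\R x_j$. If $h>\rho$, then
  $(x_1,\dots,x_j,v)$ is good.
\end{lemma}

\begin{proof}
  Condition (i) holds as $v\cdot v\ge h>\rho$. Let $w\in M$ and $k\in\Z$. If
  $|k|\ge2$, then $kv+w$ has norm at least $4h>R$. If $w\ne0$ and $v+w$ is
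  short, then
  \[
    h\le\Big|v+\frac w2\Big|^2=\frac{|v|^2+|v+w|^2}{2}-\frac{|w|^2}{4}
    <R-\frac\rho4=\rho,
  \]
  a contradiction. So $\pm v$ are the only short vectors of $M+\Z v$ outside
  $M$.
\end{proof}

In Section~\ref{S:double} we find the mean number of tuples with a given Gram
matrix. In Section~\ref{S:Q} we sum over the good Gram matrices, one column at
a time, and show that $\E S_j$ is close to $\lambda^j/j!$ while $\E B_j$ is
negligible. Section~\ref{S:H} treats the hermitian case, where a single double
count is enough.

\section{Double counting in a genus}\label{S:double}

For a positive definite $j\times j$ matrix $T$, let $r(T)$ be the mean number
of tuples in $L^j$ with Gram matrix $T$. Call $T$ \emph{admissible} if it is
positive definite and integral, with diagonal entries in $\eps\Z$. Clearly
$r(T)=0$ for every other positive definite $T$. Put
\begin{equation}\label{E:alphaj}
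  \alpha_j(T)=\Delta^{-j/2}(\det T)^{(n-j-1)/2}
  \prod_{i=0}^{j-1}\frac{\pi^{(n-i)/2}}{\Gamma((n-i)/2)},
\end{equation}
so that $\alpha_0=1$ and $\alpha_1=\alpha$.

By Witt's theorem, the rational tuples with Gram matrix $T$ form one orbit of
the orthogonal group. Counting the incident pairs (tuple, lattice) in two ways
therefore expresses $r(T)$ as a ratio of masses. Siegel \cite{Siegel} evaluated
it: if $T$ is admissible, $1\le j\le n-2$ and $L\in\cG$, then
\begin{equation}\label{E:Siegel}
  r(T)=\alpha_j(T)\lim_{q}\;q^{j(j+1)/2-nj}N_q(T).
\end{equation}
Here $q$ runs through the factorials, and $N_q(T)$ is the number of tuples in
$(L/qL)^j$ with Gram matrix congruent to $T$ modulo $q$. We need the limit
uniformly in $T$ and $j$.

\begin{lemma}[Double counting lemma]\label{L:DC}
  If $0\le j\le\ell$ and $T$ is an admissible $j\times j$ matrix, then
  $r(T)=(1+\theta)\eps^j\alpha_j(T)$ with $|\theta|\le2^{-n/5}$.
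\end{lemma}

\begin{proof}
  We may assume that $j\ge1$. Let $q$ be even. By orthogonality of characters,
  \begin{equation}\label{E:Gauss}
    q^{j(j+1)/2-nj}N_q(T)=\sum_bG(b)\,\ee\Big(-\sum_{k\le l}b_{kl}T_{kl}\Big),
  \end{equation}
  where $b=(b_{kl})_{1\le k\le l\le j}$ has entries in $q^{-1}\Z/\Z$, and
  $G(b)$ is the mean of $\ee(\sum_{k\le l}b_{kl}\,x_k\cdot x_l)$ over
  $(L/qL)^j$. Let $\tilde b$ be the symmetric matrix over $\Q/\Z$ with
  $\tilde b_{kk}=2b_{kk}$ and $\tilde b_{kl}=b_{kl}$ for $k<l$. Let $\delta(b)$
  be the index in $\Z^j$ of the kernel of $\tilde b\colon\Z^j\to(\Q/\Z)^j$.

  We have $\delta(b)=1$ precisely when $b$ is diagonal with entries in
  $\{0,\frac12\}$. The map $x\mapsto(-1)^{x\cdot x}$ is a character of $L$,
  trivial if and only if $L$ is even. So if $L$ is odd, then only $b=0$
  contributes among these $2^j$ terms, and if $L$ is even, then each of them
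  equals~$1$. Their sum is $\eps^j$ in both cases.

  Now let $b$ be arbitrary, and let $P$ be a Gram matrix of $L$. Write
  $|G(b)|^2$ as a mean over pairs of tuples $(x+y,x)$ and average over $x$
  first. This shows that $|G(b)|^2$ is at most the proportion of
  $Y\in(\Z/q\Z)^{n\times j}$ with $PY\tilde b=0$. By \eqref{E:hyp} we can write
  $P=U_1DU_2$, where $U_1,U_2\in\mathrm{GL}_n(\Z)$ and $D$ is diagonal with at
  least $n/2$ entries equal to $1$. If $PY\tilde b=0$, then the corresponding
  rows of $U_2Y$ lie in the kernel of $\tilde b$. These rows are independent
  and uniform, and so $|G(b)|\le\delta(b)^{-n/4}$.

  A free abelian group of rank $j$ has fewer than $p^j$ subgroups of prime
  index $p$. Descending one prime at a time, we see that $\Z^j$ has at most
  $\delta^j$ subgroups of index $\delta$. An abelian group of order $\delta$
  has $\delta^j$ homomorphisms to $(\Q/\Z)^j$, and each $\tilde b$ comes from
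  at most $2^j$ choices of $b$. Hence the terms of \eqref{E:Gauss} with
  $\delta(b)\ge2$ have total absolute value at most
  \[
    2^j\sum_{\delta\ge2}\delta^{2j-n/4}\le2^{3j+1-n/4}\le2^{-n/5}.
  \]
  This bound does not depend on $q$, so the result follows from
  \eqref{E:Siegel}.
\end{proof}

\section{The quadratic case}\label{S:Q}

Let $\cG$ be as in Section~\ref{S:plan}. The first two lines of
Table~\ref{tab1} rest on the following estimate.

\begin{theorem}\label{T:Q}
  Suppose that $n$ is sufficiently large and that $\cG$ is a genus of rank $n$
  satisfying \eqref{E:hyp}. Let $R\in\eps\Z$ be positive, and suppose that
  $\lambda=\lambda(R)\le n/2000$. Then
  \[
    \big|\Pr(\min(L)>R)-e^{-\lambda}\big|\le e^{-n/200}.
  \]
\end{theorem}

We first record two bounds for the Fourier transform of a sphere. Put
$\nu=n/2-1$ and $\Lambda(s)=\Gamma(\nu+1)(2/s)^\nu J_\nu(s)$, where $J_\nu$ is
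the Bessel function. If $w\in\R^n$, then the mean of $\ee(-w\cdot v)$ over the
sphere $v\cdot v=t$ in $\R^n$ equals $\Lambda(2\pi\sqrt t\,|w|)$.

\begin{lemma}\label{L:Bessel}
  \begin{enumerate}[{\rm (a)}]
  \item If $s>0$, then $|\Lambda(s)|\le3\sqrt\nu\,(2\nu/(es))^\nu$.
  \item If $s\ge\nu/2$, then $\Lambda(s)=O(e^{-n/32})$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Part (a) follows from Stirling's formula and the inequality $|J_\nu(s)|\le1$,
  see \cite[Section~10.14]{DLMF}. It implies (b) when $s\ge\nu$. The positive
  zeros $z_1,z_2,\dots$ of $J_\nu$ all exceed $\nu$, and
  $\Lambda(s)=\prod_i(1-s^2/z_i^2)$, see \cite[Section~10.21]{DLMF}. Comparing
  coefficients of $s^2$ gives $\sum_iz_i^{-2}=1/(4\nu+4)$. So if
  $\nu/2\le s\le\nu$, then
  \[
    0\le\Lambda(s)\le\exp\Big(-\frac{s^2}{4\nu+4}\Big)
    \le\exp\Big(-\frac{\nu-1}{16}\Big)=O(e^{-n/32}).\qedhere
  \]
\end{proof}

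\subsection{Adding one column to a Gram matrix}\label{s:column}

In Subsections~\ref{s:column} and~\ref{s:means} we assume the hypotheses of
Theorem~\ref{T:Q}, and also that $R\ge n/18$. A \emph{good matrix} is an
admissible matrix which is the Gram matrix of a good tuple.

Let $T$ be a good $j\times j$ matrix with $0\le j<\ell$. For $u\in\R^j$ and
$t>0$, put
\[
  T'=\begin{pmatrix}T&u\\u^{\mathsf T}&t\end{pmatrix},\qquad
  h(u,t)=t-u^{\mathsf T}T^{-1}u,\qquad a=\frac{n-j-2}{2}.
\]
Then $\det T'=h(u,t)\det T$. If $T'$ is the Gram matrix of $(x_1,\dots,x_j,v)$,
then $h(u,t)$ is the squared distance $h$ of Lemma~\ref{L:extend}. Define
\[
  f(u,t)=\kappa\max\{h(u,t),0\}^a,\qquad\text{where}\quad
  \kappa=\frac{\pi^{(n-j)/2}}{\Gamma((n-j)/2)\sqrt{\Delta\det T}}.
\]
By \eqref{E:alphaj},
\begin{equation}\label{E:ratio}
  \alpha_{j+1}(T')=\alpha_j(T)f(u,t)\qquad\text{whenever $h(u,t)>0$.}
\end{equation}

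\begin{lemma}\label{L:column}
  With $T$ as above, the following hold.
  \begin{enumerate}[{\rm (a)}]
  \item If $t\ge\rho$, then
    $\big|\sum_{u\in\Z^j}f(u,t)-\alpha(t)\big|\le\eta\,\alpha(t)$.
  \item The sum of $\eps f(u,t)$ over all $(u,t)\in\Z^j\times\eps\Z$ with
    $0<t\le R$ and $h(u,t)\le\rho$ is at most $\eta$.
  \item The sum of $\eps f(u,t)$ over all $(u,t)$ for which $T'$ is good
    differs from $2\lambda$ by at most $n\eta$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (a)~Choose $x_1,\dots,x_j\in\R^n$ with Gram matrix $T$, and let $M$ be the
  lattice they generate. Split $v\in\R^n$ into its components along and
  perpendicular to their span, and use polar coordinates for the second
  component. This shows that $f$ is the density of the image of
  $\Delta^{-1/2}\,dv$ under the map
  $v\mapsto((x_1\cdot v,\dots,x_j\cdot v),\,v\cdot v)$. The image under
  $v\mapsto v\cdot v$ has density $\alpha$. Hence $u\mapsto f(u,t)/\alpha(t)$
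  is the probability density of $(x_1\cdot v,\dots,x_j\cdot v)$ when $v$ is
  uniform on the sphere $v\cdot v=t$. This function is continuous and compactly
  supported, so Poisson summation gives
  \begin{equation}\label{E:Poisson}
    \frac1{\alpha(t)}\sum_{u\in\Z^j}f(u,t)
    =1+\sum_{w\in M\setminus\{0\}}\Lambda(2\pi\sqrt t\,|w|),
  \end{equation}
  provided that the last sum converges absolutely, as we now check.

  Each non-zero $w\in M$ satisfies $i\sqrt\rho\le|w|<(i+1)\sqrt\rho$ for some
  integer $i\ge1$. The balls of radius $\sqrt\rho/2$ about the points of $M$
  are disjoint. Comparing $j$-dimensional volumes, we find that at most
  $(2i+3)^j$ vectors $w$ belong to a given $i$. As $\rho\ge2n/45$, these
  vectors satisfy
  \[
    2\pi\sqrt t\,|w|\ge2\pi\rho\,i\ge\nu i/2.
  \]
  By Lemma~\ref{L:Bessel}(b), the vectors with $i=1$ contribute
  $O(5^je^{-n/32})=O(e^{-0.023n})$ to \eqref{E:Poisson}. For $i\ge2$ we have
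  $2i+3\le7i/2$. So by Lemma~\ref{L:Bessel}(a), the other vectors contribute in
  absolute value at most
  \[
    3\sqrt\nu\;7^j(2/e)^\nu\sum_{i\ge2}(i/2)^{j-\nu}=O(e^{-n/10}).
  \]
  The total is at most $\eta$ for large $n$.

  (b)~Let $N$ be the number of $u\in\Z^j$ with $u^{\mathsf T}T^{-1}u\le R$.
  Part~(a) with $t=9R$ gives
  \[
    N\kappa(8R)^a\le2\alpha(9R)=2\cdot9^{\nu}\alpha(R).
  \]
  The sum in (b) has at most $NR/\eps$ non-zero terms, each at most
  $\eps\kappa\rho^a$. Since $\rho/(8R)=1/10$ and $a=\nu-j/2$, it is at most
  \[
    RN\kappa\rho^a\le2R\alpha(R)\,(9/10)^\nu\,10^{j/2}.
  \]
  By Lemma~\ref{L:basic}(a), $R\alpha(R)=nV(R)/2\le n\lambda\le n^2$. So the
  sum is $O(n^2e^{-0.04n})$, which is at most $\eta$ for large $n$.

  (c)~Let $\Sigma$ be the sum of $\eps f(u,t)$ over all
  $(u,t)\in\Z^j\times\eps\Z$ with $\rho<t\le R$. It includes every term for
  which $T'$ is good. By Lemma~\ref{L:extend} the other terms have
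  $h(u,t)\le\rho$, so they sum to at most $\eta$ by (b). Part~(b) with $j=0$
  shows that the terms $\eps\alpha(t)$ of $2\lambda$ with $t\le\rho$ also sum
  to at most $\eta$. Thus $|\Sigma-2\lambda|\le2\lambda\eta+\eta$ by (a), and
  the total error is at most $(2\lambda+2)\eta\le n\eta$.
\end{proof}

\subsection{The means of $S_j$ and $B_j$}\label{s:means}

We can now estimate the quantities in Lemma~\ref{L:IE}.

\begin{lemma}\label{L:means}
  We have
  \[
    {\rm (a)}\quad\sum_{j=0}^{\ell}\Big|\E S_j-\frac{\lambda^j}{j!}\Big|
      =O(n\eta e^\lambda),\qquad\qquad
    {\rm (b)}\quad\sum_{j=0}^{\ell-1}\E B_j=O(\eta e^\lambda).
  \]
\end{lemma}

\begin{proof}
  Let $A_j$ be the sum of $\eps^j\alpha_j(T)$ over the good $j\times j$
  matrices $T$, so $A_0=1$. Deleting the last row and column of a good matrix
  leaves a good matrix. Hence \eqref{E:ratio} and Lemma~\ref{L:column}(c) give
  $|A_{j+1}-2\lambda A_j|\le n\eta A_j$ for $j<\ell$. By induction,
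  \begin{equation}\label{E:Aj}
    A_j\le(2\lambda+n\eta)^j\quad\text{and}\quad
    |A_j-(2\lambda)^j|\le(2\lambda+n\eta)^j-(2\lambda)^j
    \qquad\text{for $j\le\ell$.}
  \end{equation}

  (a)~Each member of $\cF$ of size $j$ arises from exactly $2^jj!$ good tuples.
  By Lemma~\ref{L:DC}, $\E S_j=(1+\theta_j)A_j/(2^jj!)$ with
  $|\theta_j|\le2^{-n/5}$. So by \eqref{E:Aj} the sum in (a) is at most
  \[
    \big(e^{\lambda+n\eta/2}-e^\lambda\big)+2^{-n/5}e^{\lambda+n\eta/2}
    =O(n\eta e^\lambda).
  \]

  (b)~Let $j<\ell$, let $x=(x_1,\dots,x_j)$ be a good tuple in $L$ whose set of
  pairs is counted by $B_j$, and let $M=\Z x_1+\dots+\Z x_j$. There is a short
  $v\in L$, different from each $\pm x_i$, such that $(x_1,\dots,x_j,v)$ is not
  good. By Lemma~\ref{L:extend}, the squared distance $h$ from $v$ to the span
  of $M$ is at most $\rho$.

  \smallskip\noindent\emph{Case $h>0$.}
  The Gram matrix of $(x_1,\dots,x_j,v)$ is admissible. By Lemma~\ref{L:DC},
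  \eqref{E:ratio} and Lemma~\ref{L:column}(b), the mean number of tuples $x$ in
  this case is at most $2\eta A_j$.

  \smallskip\noindent\emph{Case $h=0$.}
  Here $v\in\Q M$, and $v\notin M$ by condition~(ii). So $M$ has prime index
  $p$ in some sublattice of $L$. Fewer than $p^j$ lattices contain $\Z^j$ with
  index $p$. For each of them fix a basis matrix $C$, so that $|\det C|=1/p$.
  Then $xC\in L^j$ for one of these matrices. The tuple $xC$ determines $x$,
  and it has Gram matrix $C^{\mathsf T}TC$, where $T$ is the Gram matrix of
  $x$. Whether or not $C^{\mathsf T}TC$ is admissible, Lemma~\ref{L:DC} and
  \eqref{E:alphaj} give
  \[
    r(C^{\mathsf T}TC)\le2\eps^j\alpha_j(T)\,p^{-(n-j-1)}.
  \]
  Summing over $T$, $p$ and $C$, the mean number of tuples $x$ in this case is
  at most $2A_j\sum_pp^{2j+1-n}\le2\eta A_j$.

  \smallskip
  Therefore $\E B_j\le4\eta A_j/(2^jj!)$, and (b) follows from \eqref{E:Aj}.
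\end{proof}

\subsection{Proof of Theorem~\ref{T:Q}}

\begin{proof}[Proof of Theorem~$\ref{T:Q}$]
  Suppose first that $R<n/18$. Since $\omega_n\le(2\pi e/n)^{n/2}$ and
  $\Delta\ge1$, Lemma~\ref{L:basic}(a) gives
  $\lambda=O((2\pi e/18)^{n/2})=O(e^{-n/40})$. By Lemma~\ref{L:DC} with $j=1$,
  we have $\Pr(\min(L)\le R)\le\E|\cP(L)|\le2\lambda$. Also
  $1-e^{-\lambda}\le\lambda$, so the theorem holds in this case.

  Now suppose that $R\ge n/18$. Take means in Lemma~\ref{L:IE} and apply
  Lemma~\ref{L:means}. This gives
  \[
    \Big|\Pr(\min(L)>R)-\sum_{j=0}^\ell\frac{(-\lambda)^j}{j!}\Big|
    \le\frac{\lambda^\ell}{\ell!}+O(n\eta e^\lambda).
  \]
  By Taylor's theorem, the sum differs from $e^{-\lambda}$ by at most
  $\lambda^{\ell+1}/(\ell+1)!\le\lambda^\ell/\ell!$. As $\lambda\le n/2000$, we
  have
  \[
    \frac{\lambda^\ell}{\ell!}\le\Big(\frac{e\lambda}{\ell}\Big)^\ell
    \le(0.28)^\ell=O(e^{-n/160})
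    \qquad\text{and}\qquad n\eta e^\lambda=O(e^{-n/60}).
  \]
  The total error is at most $e^{-n/200}$ for large $n$.
\end{proof}

\section{The hermitian case}\label{S:H}

Let $m$ be a multiple of $15$ and let $\zeta$ be a primitive $m$th root of
unity. Put $K=\Q(\zeta)$, $F=\Q(\zeta+\zeta^{-1})$ and $d=[F:\Q]=\varphi(m)/2$.
Let $r=200$ and $n=2rd$. We use the functions in \eqref{E:lambda} with
$\Delta=1$ and $\eps=2$. The third line of Table~\ref{tab1} is the following
result.

\begin{theorem}\label{T:H}
  Suppose that $15\mid m$ and that $n=200\,\varphi(m)$ is sufficiently large.
  If $k$ is a positive even integer with $\omega_nk^{n/2}\le m-1$, then there
  is an even unimodular lattice of rank $n$ with minimum at least $k$.
\end{theorem}

\subsection{A hermitian genus and its theta series}

Give $W=K^r$ the hermitian form $\langle x,y\rangle=\sum_ix_i\overline{y_i}$,
and the positive definite rational form
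$x\cdot y=\Tr_{K/\Q}\langle x,y\rangle$. Let $\cO_K$ and $\cO_F$ be the rings
of integers, and let $\fd$ be the different of $F$. The next lemma is in
essence contained in \cite{Bayer}; we include a proof.

\begin{lemma}\label{L:exist}
  There is an $\cO_K$-lattice $L_0$ in $W$ with $L_0^*=L_0$ and
  $\langle x,x\rangle\in\fd^{-1}$ for all $x\in L_0$. Any such lattice is even
  and unimodular of rank $n$ over $\Z$.
\end{lemma}

\begin{proof}
  As $15\mid m$, no finite prime ramifies in $K/F$
  \cite[Proposition~2.15]{Washington}. So the different of $K$ is $\fd\cO_K$,
  and the dual of an $\cO_K$-lattice $L$ is
  $L^*=\{y\in W:\langle L,y\rangle\subseteq\fd^{-1}\cO_K\}$.

  Let $\fp$ be a prime of $F$, and let $\gamma\in F_\fp$ generate $\fd^{-1}$ at
  $\fp$. Non-degenerate hermitian spaces over $K\otimes_FF_\fp$ are classified
  by their rank and their determinant modulo norms. Now $\gamma^r$ is a norm,
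  because $r$ is even. So $W\otimes_FF_\fp$ has an orthogonal basis whose
  vectors $y$ satisfy $\langle y,y\rangle=\gamma$. When $\fp\nmid\fd$ we take
  $\gamma=1$ and the standard basis. The local lattices spanned by these bases
  are the completions of a lattice $L_0$ with both stated properties. The last
  assertion holds since $x\cdot x=2\Tr_{F/\Q}\langle x,x\rangle$.
\end{proof}

Let $U$ be the unitary group of $W$, let $\A$ be the adele ring of $F$, and let
$\cH$ be the orbit of $L_0$ under $U(\A)$. The two properties in
Lemma~\ref{L:exist} are local, so they hold for every $L\in\cH$. The group
$U(F)$ has finitely many orbits on $\cH$, and we weight each of them by the
reciprocal of the order of its stabiliser. For $z$ in the upper half-plane, let
$\Theta(z)$ be the resulting mean of $\sum_{x\in L}e^{\pi iz\,x\cdot x}$.

For $\beta\in F$, let $\beta_1,\dots,\beta_d$ be its real conjugates, let
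$\fc_\beta=\{c\in\cO_F:c\beta\in\cO_F\}$, and let $D(\beta)$ be the index of
$\fc_\beta$ in $\cO_F$.

\begin{lemma}\label{L:SW}
  There are complex numbers $G(\beta)$, with $G(\beta)=1$ for $\beta\in\Z$ and
  $|G(\beta)|\le D(\beta)^{-r}$ for all $\beta\in F$, such that
  \[
    \Theta(z)=1+\sum_{\beta\in F}G(\beta)\prod_{s=1}^d(z+\beta_s)^{-r}.
  \]
\end{lemma}

\begin{proof}
  The double count for $U$ is the Siegel--Weil formula
  \cite[Th\'eor\`eme~5]{Weil}. For $r>2$ and a Schwartz--Bruhat function $\Phi$
  on $W_\A=W\otimes_F\A$, it states that
  \[
    \int_{U(F)\backslash U(\A)}\sum_{x\in W}\Phi(g^{-1}x)\,dg
    =\Phi(0)+\sum_{\beta\in F}\int_{W_\A}\Phi(x)\,
      \psi(\beta\langle x,x\rangle)\,dx.
  \]
  Here $dg$ is the invariant probability measure, $W_\A/W$ has volume $1$, and
  $\psi$ is the character of $\A/F$ which equals $\ee$ at each real place. Take
  $\Phi$ to be $e^{\pi iz\,x\cdot x}$ on $W\otimes_\Q\R$, times the indicator
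  function of the closure of $L_0$ at the finite places. The left side is then
  $\Theta(z)$.

  As $L_0$ has covolume $1$, the measure $dx$ is the product of Euclidean
  measure and the Haar measure giving this closure volume $1$. The $s$th real
  place contributes a Gaussian integral in $2r$ variables, with value
  $(-i(z+\beta_s))^{-r}=(z+\beta_s)^{-r}$. The finite places contribute the
  mean $G(\beta)$ of $\ee(-\Tr_{F/\Q}(\beta\langle x,x\rangle))$ over
  $x\in L_0/qL_0$, where $q$ is any positive integer in $\fc_\beta$. This mean
  is $1$ if $\beta\in\Z$.

  As in the proof of Lemma~\ref{L:DC}, $|G(\beta)|^2$ is at most the proportion
  of $y\in L_0/qL_0$ with $x\cdot(\beta y)\in\Z$ for all $x\in L_0$. This
  condition says that $\beta y\in L_0$. Since $L_0$ is locally free of rank
  $2r$ over $\cO_F$, it is equivalent to $y\in\fc_\beta L_0$, and the
  proportion is $D(\beta)^{-2r}$.
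\end{proof}

\subsection{A sum over the field $F$}

The terms with $\beta\notin\Z$ must be bounded uniformly as the degree $d$
grows. Height estimates play a similar role for non-integral lattices in
\cite{GSV}, and our counting argument is in the spirit of \cite{LM}.

\begin{lemma}\label{L:height}
  Let $\xi\in[-\frac12,\frac12]$, and for $\beta\in F$ put
  \[
    H(\beta)=D(\beta)\prod_{s=1}^d\Big(1+\frac{(\xi+\beta_s)^2}{e^2}\Big)^{1/2}.
  \]
  \begin{enumerate}[{\rm (a)}]
  \item If $\beta\ne0$, then $H(\beta)\ge(4/3)^{d/20}$.
  \item If $Y\ge1$, then at most $10^dY^2$ elements $\beta\in F$ satisfy
    $H(\beta)\le Y$.
  \item $\sum_{\beta\ne0}H(\beta)^{-r}\le2(2/3)^d$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (a)~The ideal $\beta\fc_\beta$ is non-zero and integral, so
  $D(\beta)\prod_s|\beta_s|\ge1$. Put $u_s=\xi+\beta_s$. Since $10/e^2>4/3$,
  \[
    |\beta_s|\le\frac12+|u_s|\le\frac34+u_s^2
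    \le\frac34\Big(1+\frac{u_s^2}{e^2}\Big)^{10}.
  \]
  Multiplying over $s$ and using $D(\beta)\ge1$ gives
  $1\le(3/4)^dH(\beta)^{20}$.

  (b)~Write $\xi+\beta_s=e\tan\theta_s$ with $|\theta_s|<\pi/2$, so that
  $H(\beta)=D(\beta)/\prod_s\cos\theta_s$. Let $\beta'\ne\beta$ have angles
  $\theta'_s$. The ideal $(\beta-\beta')\fc_\beta\fc_{\beta'}$ is non-zero and
  integral, so
  \[
    1\le D(\beta)D(\beta')\prod_{s}|\beta_s-\beta'_s|
    =H(\beta)H(\beta')\prod_se\,|\sin(\theta_s-\theta'_s)|.
  \]
  Divide $(-\pi/2,\pi/2)^d$ into $N^d$ equal cubes, where
  $N=\lceil9Y^{2/d}\rceil\le10Y^{2/d}$. Suppose that $H(\beta),H(\beta')\le Y$
  and that the two vectors of angles lie in the same cube. Then
  $1\le Y^2(\pi e/N)^d$, which is false because $\pi e<9$. So each cube
  accounts for at most one element with $H(\beta)\le Y$.

  (c)~Put $Y_0=(4/3)^{d/20}$. By (a) and (b), the sum is at most
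  \[
    r\int_{Y_0}^\infty10^dY^2\,Y^{-r-1}\,dY
    =\frac{r}{r-2}\Big(10\,(3/4)^{(r-2)/20}\Big)^d.
  \]
  For $r=200$ we have $10\,(3/4)^{9.9}<0.6$, and (c) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{T:H}}

\begin{proof}[Proof of Theorem~$\ref{T:H}$]
  Write $\Theta(z)=1+\sum_tc(t)e^{\pi izt}$, where $t$ runs over the positive
  even integers. Thus $c(t)$ is the mean number of vectors of norm $t$ in a
  lattice of $\cH$. Since $rd=n/2$ is divisible by $4$, the Lipschitz summation
  formula shows that the terms with $\beta\in\Z$ in Lemma~\ref{L:SW} sum to
  \[
    \sum_{\beta\in\Z}(z+\beta)^{-n/2}
    =\frac{(2\pi)^{n/2}}{\Gamma(n/2)}\sum_{l\ge1}l^{n/2-1}\ee(lz)
    =\sum_t2\alpha(t)e^{\pi izt}.
  \]
  Let $z=\xi+ie$ with $|\xi|\le\frac12$. By Lemmas~\ref{L:SW}
  and~\ref{L:height}(c), the terms with $\beta\notin\Z$ have total absolute
  value at most
  \[
    e^{-n/2}\sum_{\beta\ne0}H(\beta)^{-r}\le2e^{-n/2}(2/3)^d.
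  \]
  Multiplying by $e^{-\pi izt}$ and integrating over $\xi$, we obtain
  \begin{equation}\label{E:coef}
    |c(t)-2\alpha(t)|\le2\exp(\pi et-n/2)\,(2/3)^d.
  \end{equation}

  The inequality $\varphi(m)\ge\sqrt{m/2}$ gives $m\le n^2$. So
  $\pi ek\le(n+5\log n)/2+O(1)$ by Lemma~\ref{L:basic}(b). As $d=n/400$, the
  right side of \eqref{E:coef} is $O(n^{5/2}(2/3)^{n/400})$ for $t<k$. There
  are fewer than $n$ such values of $t$. Hence, for large $n$,
  Lemma~\ref{L:basic}(a) gives
  \[
    \sum_{0<t<k}c(t)<2\lambda(k-2)+1\le V(k)+1\le m.
  \]
  Some $L\in\cH$ therefore has fewer than $m$ non-zero vectors of norm less
  than $k$. The group $\langle\zeta\rangle$ of order $m$ preserves norms and
  acts freely on $L\setminus\{0\}$, so $L$ has no such vectors. By
  Lemma~\ref{L:exist}, $L$ is even and unimodular.
\end{proof}

\begin{remark}\label{R:limit}
  The series for $e^{-\lambda}$ cannot usefully be truncated before about
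  $\lambda$ terms, while a good tuple has at most $n$ entries. So the argument
  of Section~\ref{S:Q} is confined to $\lambda=O(n)$. The gain in
  Section~\ref{S:H} is $m$, which is $O(n\log\log n)$. We have not optimised
  the constants in Table~\ref{tab1}, but doing so would not answer
  Problem~\ref{P:open}.
\end{remark}

\begin{proof}[Proof of Theorem~$\ref{T:main}$]
  The third line of Table~\ref{tab1} is Theorem~\ref{T:H}. For the first two
  lines, let $\cG$ be the unimodular genus of the given type. There is nothing
  to prove if $k=\eps$, so let $R=k-\eps>0$. By Lemma~\ref{L:basic}(a),
  $\lambda\le V(k)/2\le n/2000$. Theorem~\ref{T:Q} now gives
  \[
    \Pr(\min(L)\ge k)\ge e^{-\lambda}-e^{-n/200}\ge\tfrac12e^{-\lambda}
    \ge\tfrac12e^{-V(k)/2}>0.\qedhere
  \]
\end{proof}

Finally we derive \eqref{E:all} and \eqref{E:some}. Let $\omega_nt^{n/2}=X$,
and take $k$ in Theorem~\ref{T:main} as large as possible, so that $k>t-2$. By
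Lemma~\ref{L:basic}(b) we have $t\ge n/18$. So the lattice obtained has density
at least $2^{-n}X(1-2/t)^{n/2}\ge e^{-19}X2^{-n}$. With $X=n/1000$, this bound
and Lemma~\ref{L:basic}(b) give \eqref{E:all}. If $m$ is the product of all
primes up to a growing bound, then $m/\varphi(m)$ has order $\log\log m$ by
Mertens' theorem. Thus $X=m-1$ has order $n\log\log n$, which gives
\eqref{E:some}.

\end{document}
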